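# A Ney–Spitzer theorem for nilpotent groups, and the Martin boundary of the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Ney–Spitzer theorem to finitely supported random walks on nilpotent groups. Limits of Martin kernels are governed by the initial directions of sub-Finsler geodesics in the asymptotic cone. This holds in every direction for groups of class two, and on a dense open set of directions in general. For the discrete Heisenberg group we determine the whole Martin compactification. Its boundary is a circle of minimal functions together with a copy of $\mathbb Z^2$ of non-minimal ones. We also show that, outside the trivial critical case, the Martin boundary of a torsion-free nilpotent group is minimal only when the group is abelian. Finally, simple random walk on the Heisenberg group has unstable Martin boundary.

## 1. Introduction

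### 1.1 Previous results

The *extremal* positive harmonic functions on nilpotent groups have been much studied. For irreducible walks they are characters (Margulis [M]). On the Heisenberg group, the additional space-time ones were described for the standard generators by Vershik–Malyutin [VM] and Handelman [Ha]. Benoist [B] classified the extremal harmonic functions of all finitely supported measures on that group.

The *full* Martin compactification asks for more: which functions are limits of ratios of Green functions, and along which sequences? For $\mathbb Z^d$, Ney and Spitzer [NS] answered this in 1966 (see [W, §25.B]). The boundary is the sphere of directions, and all its points are minimal.

For nonabelian nilpotent groups the problem has remained open. Dussaule and Gekhtman [DG, §1.1] record that neither the homeomorphism type of the boundary nor its minimality is known. Large deviation principles are available [BC, T, HLS], but their $e^{o(n)}$ errors do not control ratios. Hueber and Müller [HM] treated a continuous analogue on the real Heisenberg group, where the Green kernel has an explicit integral formula.

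### 1.2 Setting

Let $\Gamma\ne1$ be a finitely generated torsion-free nilpotent group of class $q$. Let $\mu$ be a positive measure whose support $S$ is finite and generates $\Gamma$ as a semigroup. Put
$$g(y)=\sum_{k\ge0}\mu^{*k}(y),\qquad K(x,y)=\frac{g(x^{-1}y)}{g(y)},\qquad Ph(x)=\sum_s\mu(s)h(xs).$$
A sequence $y_i\to\infty$ converges in the Martin compactification if $K(\cdot,y_i)$ converges pointwise. The limits are harmonic ($Ph=h$) and form the *Martin boundary*.

View $\Gamma$ as a lattice in its Mal'cev completion, identified with its Lie algebra $\mathfrak n$. Write $\mathfrak n=V_1\oplus\dots\oplus V_q$, where $\mathfrak n_j=V_j\oplus\dots\oplus V_q$ is the lower central series. Fix an inner product making this sum orthogonal. Let $\pi_j$ be the projection to $V_j$, and put $V=V_1$ and $\bar x=\pi_1x$. For $\theta\in V$ set
$$\mu_\theta(s)=\mu(s)e^{\langle\theta,\bar s\rangle},\qquad \Phi(\theta)=\sum_s\mu_\theta(s),\qquad D=\{\Phi\le1\},\qquad \Sigma=\{\Phi=1\}.$$
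By Margulis's theorem and Choquet theory, the positive harmonic functions with $h(1)=1$ are exactly
$$h_\nu(x)=\int_\Sigma e^{\langle\theta,\bar x\rangle}\,d\nu(\theta),\qquad \nu\in\operatorname{Prob}(\Sigma).$$
The map $\nu\mapsto h_\nu$ is a homeomorphism, and $h_\nu$ is minimal exactly when $\nu$ is a point mass.

In the critical case $\min\Phi=1$ there is only one such function. So we assume $\min\Phi<1$. This covers all probability measures with nonzero drift, and all measures $\lambda p$ with $p$ a probability and $\lambda$ below the inverse spectral radius. Replacing $\mu$ by $\mu_\theta$ only translates $D$ and multiplies $K$ by a character. We therefore **assume throughout that $\Phi(0)=e^{-\kappa}<1$.**

Excluding torsion loses nothing. Margulis's theorem gives $g(cy)/g(y)\to1$ for torsion elements $c$, so dividing by the finite torsion subgroup does not change the limits of $K$.

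The body $D$ is compact and convex, $0$ is an interior point, and $\Sigma$ is smooth with positive curvature. For $v\neq0$, let $\vartheta(v)\in\Sigma$ be the point with outer normal $v$. The support function
$$\|v\|=\max_{\theta\in D}\langle\theta,v\rangle=\langle\vartheta(v),v\rangle$$
is a possibly asymmetric norm, smooth away from $0$.

Let $\delta_t$ act on $V_j$ by $t^j$, and put $x^{(n)}=\delta_{1/n}x$. The group laws $\xi*_n\eta=\delta_{1/n}(\delta_n\xi\cdot\delta_n\eta)$ are polynomial in $\xi,\eta,1/n$. Their limit is the law $*$ of a Carnot group $G=(\mathfrak n,*)$, the asymptotic cone of $\Gamma$.

A Lipschitz curve $\gamma$ in $G$ is *horizontal* if its left-translated velocity lies in $V$. Its length is $\int\|\dot{\bar\gamma}\|$. Let $d(\xi)$ be the least length of a horizontal curve from $0$ to $\xi$. A *geodesic to $\xi$* is a curve attaining this minimum. It has *initial covector* $\theta$ if, when run at constant speed, $\vartheta(\bar\gamma(t))\to\theta$ as $t\downarrow0$. Let $\Theta(\xi)\subset\Sigma$ be the closure of the set of initial covectors of geodesics to $\xi$. Finally, put
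$$\mathcal R_j(\gamma)=\sum_t\operatorname{Ad}(\gamma(t))V_j,\qquad 
\Omega=\{\xi\ne0:\ \mathcal R_2(\gamma)=\mathfrak n_2\text{ for every geodesic $\gamma$ to }\xi\}.$$
In the language of control theory, $\xi\in\Omega$ means that no geodesic to $\xi$ is a Goh abnormal.

A sequence $y_n\in\Gamma$, indexed by an infinite set of positive integers, has *direction* $\xi\neq0$ if $y_n^{(n)}\to\xi$. Every sequence tending to infinity has a subsequence which, reindexed by word length, has a direction.

### 1.3 New results

**Theorem 1.**

(a) *The set $\Omega$ is open and dense in $G$, and equals $G\setminus\{0\}$ if $q\le2$. For almost every $\xi\in G$, the set $\Theta(\xi)$ is a single point $\theta(\xi)$.*

(b) *Let $y_n$ have direction $\xi\in\Omega$. Every limit point of $K(\cdot,y_n)$ is of the form $h_\nu$ with $\nu$ supported on $\Theta(\xi)$. In particular, if $\Theta(\xi)=\{\theta(\xi)\}$, then*
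$$K(x,y_n)\longrightarrow e^{\langle\theta(\xi),\bar x\rangle}\quad\text{for all }x\in\Gamma .$$

(c) *Fix a bounded Borel fundamental domain $F$ for $\Gamma$, and define $y_n(\xi)\in\Gamma$ by $\delta_n\xi\in y_n(\xi)F$. For each $x$, the functions $\xi\mapsto K(x,y_n(\xi))$ converge to $e^{\langle\theta(\xi),\bar x\rangle}$ locally in measure on all of $G$.*

Now let $J$ be rotation of $\mathbb R^2$ by $\pi/2$. The Heisenberg group $H_3(\mathbb Z)$ is generated by $(e_1,0)$ and $(e_2,0)$ under the law
$$(v,z)(v',z')=\big(v+v',\ z+z'+\tfrac12\langle Jv,v'\rangle\big).$$
For $v\ne0$ define $\theta(v,z)\in\Sigma$ as follows. If $z=0$, it is $\vartheta(v)$. Otherwise take the unique cap $D\cap\{\langle\cdot,v\rangle\ge t\}$ with
$$\frac{\text{area of the cap}}{(\text{length of its chord})^2}=\frac{|z|}{|v|^2}.$$
Run its boundary arc counterclockwise if $z>0$ and clockwise if $z<0$. Then $\theta(v,z)$ is the starting point of the arc.

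**Theorem 2.** *Let $\Gamma=H_3(\mathbb Z)$ and $y_i=(v_i,z_i)\to\infty$.*

(a) *If $|v_i|\to\infty$, then $K(x,y_i)-e^{\langle\theta(y_i),\bar x\rangle}\to0$ for every $x$.*

(b) *If $v_i=v$ is constant, then $K(\cdot,y_i)\to h_{\nu_v}$, where*
$$d\nu_v(\theta)\ \propto\ e^{-\langle\theta,v\rangle}\,\frac{|d\theta|}{|\nabla\Phi(\theta)|}$$
*and $|d\theta|$ is arclength on $\Sigma$.*

*The Martin boundary is homeomorphic to the radial compactification $\mathbb Z^2\sqcup S^1$ of $\mathbb Z^2$. Its minimal points are those of the circle.*

**Theorem 3.**

(a) *Every point of the Martin boundary is minimal if and only if $\Gamma$ is abelian.*

(b) *Let $p$ be uniform on $\{(\pm e_1,0),(\pm e_2,0)\}\subset H_3(\mathbb Z)$, and let $\lambda\ne\lambda'$ lie in $(0,1)$. Some sequence converges in the Martin compactification of $\lambda p$ but not in that of $\lambda'p$.*

Part (a) answers the minimality question in [DG]. Part (b) says that this walk is not stable in the sense of Picardello and Woess (see [W, §28.A]). Instability was known for reflected walks on a half-space [I]. I know of no earlier example of a finitely supported walk on a group.

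Two things are not settled here. In class at least three, we make no pointwise claim on the nowhere dense complement of $\Omega$. Beyond $H_3(\mathbb Z)$, we do not determine which mixtures occur when $\Theta(\xi)$ has several points.

### 1.4 Method

The Martin kernel describes the first few steps of a random path to $y$. Large deviations describe the same path at the scale $n$ of $y$. To connect these scales, we show that permuting the first $r$ steps changes their probability by a factor at most $\exp(Cr\min(r,n/r)^{-1/7})$. The steps are then nearly exchangeable at every intermediate scale. The errors are summable over dyadic scales, so the direction of the path cannot change between scale $1$ and scale $\varepsilon n$.

Lemma 4 is a form of the second-variation argument behind Goh's condition. The density proof in §6 adapts the argument of Agrachev [A] and Rifford–Trélat [RT].

## 2. Preliminaries

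Let $\ell$ be word length for $S\cup S^{-1}$, and $B_r$ the ball of radius $r$. The symbol $|\cdot|$ denotes the Euclidean norm. Constants $C$ may change from line to line. We use the following standard facts (Mal'cev; Guivarc'h [G]).

- Balls grow polynomially, and $\ell(x)\asymp\max_j|\pi_jx|^{1/j}$.
- The map $\pi_j$ is a homomorphism from $\Gamma_j=\Gamma\cap\mathfrak n_j$ onto a lattice in $V_j$, with kernel $\Gamma_{j+1}$.

In particular $\ell(a^m)\le C_a\sqrt{|m|}$ for $a\in\Gamma_2$.

Every $x$ is a product of at most $C\ell(x)$ elements of $S$. Concatenating words, and decomposing at the first visit to $x$, give respectively
$$g(xyx')\ge e^{-C(\ell(x)+\ell(x'))}g(y),\qquad g(x)g(y)\le g(1)g(xy).\tag{1}$$
The measure $\mu_\theta$ has mass at most $1$ for $\theta\in D$, and $\mu$ has mass $e^{-\kappa}$. Hence
$$\mu^{*k}\{x:\bar x=v\}\le e^{-\max(\|v\|,\kappa k)}.\tag{2}$$

**Lemma 1.** *For $v\in\pi_1\Gamma$ there is $x\in\Gamma$ with $\bar x=v$, $\ell(x)\le C|v|$ and $g(x)\ge e^{-\|v\|-C\sqrt{|v|}}$.*

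*Proof.* Assume $v\ne0$. Put $\theta=\vartheta(v)$ and write $v=t\nabla\Phi(\theta)$. Let $k=\lceil t\rceil\asymp|v|$. The projection of the probability $\mu_\theta$ has mean $\nabla\Phi(\theta)$. By Chebyshev's inequality, some $x'\in B_k$ satisfies $|\bar x'-v|\le C\sqrt k$ and $\mu_\theta^{*k}(x')\ge1/(2\#B_k)$. Then $g(x')\ge e^{-\|v\|-C\sqrt k}$. Correct the projection by a word of length $O(\sqrt k)$ and use (1). ∎

By Chow's theorem and Arzelà–Ascoli, $d$ is continuous and geodesics exist. If $\xi_i\to\xi$, constant-speed geodesics to $\xi_i$ have a subsequence converging uniformly to a geodesic to $\xi$.

Brackets below are those of $G$. A horizontal curve from $0$ satisfies
$$\operatorname{Ad}(\gamma(t))v-v=\int_0^t\operatorname{Ad}(\gamma)[\dot{\bar\gamma},v].$$
Thus $\mathcal R_j\subset V_j+\mathcal R_{j+1}$, and
$$\mathcal R_j(\gamma)=\mathfrak n_j\ \Longrightarrow\ \mathcal R_{j+1}(\gamma)=\mathfrak n_{j+1}.\tag{3}$$

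## 3. Random paths follow geodesics

For a word $w=s_1\dots s_m$ with letters in $B_1$, put $\#w=m$, and let $X_k$ be the product of its first $\min(k,m)$ letters. At scale $n$, let $\gamma_w$ be the piecewise linear curve with $\gamma_w(k/n)=X_k^{(n)}$.

If $\#w=O(n)$, these curves are uniformly bounded and uniformly Lipschitz. Every uniform limit as $n\to\infty$ is horizontal. Indeed,
$$X_{k+1}^{(n)}=X_k^{(n)}*(\bar s_{k+1}/n)+O(n^{-2}),$$
and the derivatives of the curves converge weak-$*$.

Give a word in $S$ the weight $\mu(w)=\prod\mu(s_i)$. Let $\mathbb P_y(w)=\mu(w)/g(y)$ on the words with product $y$. For $r\le\ell(y)$,
$$\mathbb P_y(w\text{ begins with }s_1\dots s_r)=\mu(s_1)\cdots\mu(s_r)\,K(s_1\cdots s_r,y).\tag{4}$$

**Lemma 2.** *Let $y_n$ have direction $\xi$, and put $T=(d(\xi)+1)/\kappa$. Then $-\frac1n\log g(y_n)\to d(\xi)$ and $\mathbb P_{y_n}(\#w\le Tn)\to1$. Every limit law of $\gamma_w|_{[0,T]}$ is carried by geodesics to $\xi$.*

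*Proof.* Let $\gamma:[0,1]\to G$ be a geodesic to $\xi$, and let $M=\lceil\sqrt n\rceil$. Choose $p_i\in\pi_1\Gamma$ within $O(1)$ of $n\bar\gamma(i/M)$, with $p_0=0$. Apply Lemma 1 to $p_i-p_{i-1}$ to obtain $x_i$. By (1), the product $x=x_1\cdots x_M$ satisfies $g(x)\ge e^{-nd(\xi)-o(n)}$.

Spell each $x_i$ with exactly $AM$ letters of $B_1$, for a fixed integer $A$. The projected rescaled paths converge to $\bar\gamma(t/A)$. A horizontal curve from $0$ is determined by its projection, so $x^{(n)}\to\xi$. Therefore $\ell(x^{-1}y_n)=o(n)$, and (1) gives
$$g(y_n)\ge e^{-nd(\xi)-o(n)}.$$

Words longer than $Tn$ have total weight $O(e^{-\kappa Tn})$, which is negligible in comparison. Now fix a partition of $[0,T]$. By (2), the words of length at most $Tn$ whose polygon inscribed in $\bar\gamma_w$ has length at least $L$ have total weight at most $n^{O(1)}e^{-nL}$. Taking $L>d(\xi)$ shows that limit curves almost surely have length at most $d(\xi)$. So they are geodesics.

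Finally, pass to a subsequence along which the laws converge. For a fine enough partition, the polygon has length at least $d(\xi)-\varepsilon$ with probability eventually at least $1/2$. The same bound then gives $g(y_n)\le n^{O(1)}e^{-n(d(\xi)-\varepsilon)}$. ∎

## 4. Commutators change the Green function little

**Proposition A.** *Let $\xi\in\Omega$. There are a neighbourhood $W$ of $\xi$ and constants $C,\varepsilon>0$ such that the following holds for large $n$. If $y^{(n)}\in W$, $1\le r\le\varepsilon n$ and $c\in\Gamma_2\cap B_r$, then*
$$|\log g(cy)-\log g(y)|\le Cr\min(r,n/r)^{-1/7}.$$

We treat small $r$ first, then the second layer of $c$, then its higher layers.

### 4.1 A quantitative form of Margulis's theorem

**Lemma 3.** *There is $\beta>0$ such that the following holds for large $n$. Suppose $h>0$ on $B_{n+1}$ and $|Ph/h-1|\le1/n$ on $B_n$. Then $|\log h(c)-\log h(1)|\le n^{-\beta}$ for all $c\in\Gamma_2$ with $\ell(c)\le n^\beta$.*

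*Proof.* We use induction on $\dim\mathfrak n_2$. The abelian case is trivial. Otherwise let $z$ be a primitive element of the central lattice $\Gamma_q$. Since $\mu(s)h(xs)\le2h(x)$, we have
$$h(xx')\le e^{C\ell(x')}h(x)\quad\text{when }\ell(x)+\ell(x')\le3n/4.\tag{5}$$

Put $Zh(x)=h(xz)$. For a suitable fixed $p$, the average $\tilde P$ of $I,P,\dots,P^p$ can be written as $\alpha(I+Z)+P'$. Here $\alpha>0$, and $P'$ is a nonnegative convolution operator, which commutes with $Z$. Let $N=\lfloor\sqrt n\rfloor$. On $B_{2n/3}$ we have $\tilde P^Nh=(1+O(1/N))h$. For $x\in B_{n/2}$ and $i\in\{-1,0,1\}$,
$$\tilde P^Nh(xz^i)=\sum_{m=0}^N\sum_{k\in\mathbb Z}a_{m,k}\binom m{k-i},\qquad a_{m,k}=\binom Nm\alpha^m(P'^{\,N-m}h)(xz^k)\ge0.$$

Take $i=0$ and weight the terms by $2^{-k}$, or by $2^{-(m-k)}$. The resulting sums are $(\tilde P-\frac\alpha2Z)^Nh(x)$ and $(\tilde P-\frac\alpha2I)^Nh(x)$. By (5), both are at most $e^{-N/C}h(x)$. So for a small fixed $\varepsilon$, the terms with $\min(k,m-k)\le\varepsilon N$ contribute an exponentially small fraction of $h(x)$.

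The remaining terms satisfy $\binom mk^2\le(1+C/N)\binom m{k-1}\binom m{k+1}$. By Cauchy–Schwarz,
$$h(x)^2\le(1+C/N)\,h(xz)\,h(xz^{-1}).$$

Fix $x\in B_{n/4}$ and put $\phi(i)=\log h(xz^i)$. For $|i|\le N$ its second differences are at least $-C/N$. Using (5) and $\ell(z^i)\le C\sqrt i$, we get for $1\le i\le N$
$$\pm i\,(\phi(1)-\phi(0))-Ci^2/N\le\phi(\pm i)-\phi(0)\le C\sqrt i.$$
The choice $i=\lfloor N^{2/3}\rfloor$ gives $|\log h(xz)-\log h(x)|\le Cn^{-1/6}$.

Let $m=\lfloor n^{1/(7q+7)}\rfloor$. Two points of $B_{m+1}$ with the same image in $\Gamma/\langle z\rangle$ differ by $z^k$ with $|k|\le Cm^q$. So their values of $\log h$ differ by $o(1/m)$. Define a function on the ball of radius $m+1$ in the torsion-free group $\Gamma/\langle z\rangle$ by evaluating $h$ at a shortest preimage. This function satisfies the hypothesis with $m$ in place of $n$. The induction hypothesis finishes the proof. ∎

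### 4.2 The second layer

Put $H(v)=\|v\|$ if $\|v\|\ge\kappa$, and $H(v)=(\|v\|^2+\kappa^2)/(2\kappa)$ otherwise. Then $\nabla H$ is Lipschitz, and
$$\|v\|\le H(v)\le\max(\|v\|,\kappa).$$
For bounded measurable $u:[0,1]\to V$, put $\mathcal A(u)=\frac12\iint_{t'<t}[u(t'),u(t)]\in V_2$.

**Lemma 4.** *For every such $u$ and every $\zeta\in V_2$, there is $u'$ with*
$$\int u'=\int u,\quad \mathcal A(u')=\mathcal A(u)+\zeta,\quad \sup|u'-u|\le C|\zeta|^{1/2},\quad \int H(u')\le\int H(u)+C|\zeta|.$$
*The constant does not depend on $u$.*

*Proof.* The vector $\zeta$ is a sum of boundedly many brackets $[v_1,v_2]$ with $|v_i|\le C|\zeta|^{1/2}$. We may treat them one at a time.

Let $b=\dim V$. Consider the real functions that are constant on each of $4b+4$ equal subintervals. On this space the alternating form
$$\varpi(f_1,f_2)=\tfrac12\iint_{t'<t}\big(f_1(t')f_2(t)-f_2(t')f_1(t)\big)$$
is nondegenerate, because the matrix $(\operatorname{sgn}(j-i))$ of even size is invertible. Impose the $2b+1$ linear conditions
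$$\int f=0,\qquad\int f(t)\Big(\int_0^tu\Big)dt=0,\qquad\int f\,\nabla H(u)=0.$$
The solution space has dimension at least $2b+3$, so it is not isotropic. By compactness of the Grassmannian, it contains $f_1,f_2$ with $\varpi(f_1,f_2)=1$ and $\sup|f_i|\le C(b)$.

Put $u'=u+f_1v_1+f_2v_2$. The first two conditions remove the cross terms in $\mathcal A(u')$, leaving $\mathcal A(u)+[v_1,v_2]$. The third removes the linear term in the Taylor expansion of $\int H(u')$. ∎

**Lemma 5.** *Let $R=M^2$ be a perfect square, let $\mu^{*R}(z)>0$, and let $c\in\Gamma_2\cap B_r$ with $r\le R$. There is $z'\in B_{CR}$ with $z'^{-1}cz\in\Gamma_3$ and*
$$g(z')\ge\exp(-Cr^2/R-CR^{3/4})\,\mu^{*R}(z).$$

*Proof.* There is a factorization $z=z_1\cdots z_M$ with $z_i\in B_M$ and $\mu^{*R}(z)\le(\#B_M)^M\prod\mu^{*M}(z_i)$. Let $u=\bar z_i/M$ on the $i$th of $M$ equal subintervals. By (2),
$$\mu^{*R}(z)\le\exp\Big(CM\log(2M)-R\int H(u)\Big).$$
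Also
$$\pi_2z=\sum_i\pi_2z_i+\tfrac12\sum_{i<j}[\bar z_i,\bar z_j]=R^2\mathcal A(u)+O(M^3).$$

Apply Lemma 4 with $\zeta=\pi_2c/R^2=O(r^2/R^2)$. The resulting $u'$ is uniformly bounded. Choose $p_i\in\pi_1\Gamma$ within $O(1)$ of $R\int_0^{i/M}u'$, with $p_0=0$ and $p_M=\bar z$. Let $x_i$ be given by Lemma 1 for $p_i-p_{i-1}$, and put $x=x_1\cdots x_M$. Then
$$-\log g(x)\le R\int\|u'\|+CM^{3/2}\le R\int H(u)+Cr^2/R+CM^{3/2}.$$

Replacing the curve $R\int_0^tu'$ by the polygon $(p_i)$ changes its area by $O(M^2)$ on each piece. Hence $\pi_2x=R^2\mathcal A(u')+O(M^3)$. So $x^{-1}cz\in\Gamma_2$, and $\pi_2(x^{-1}cz)=O(M^3)$. This element is therefore congruent modulo $\Gamma_3$ to an element $c'$ of length $O(M^{3/2})$. Take $z'=xc'$ and use (1). ∎

### 4.3 The higher layers

**Lemma 6.** *Let $\xi\in\Omega$. There are a neighbourhood $W_0$ of $\xi$ and constants $C,\varepsilon_0>0$ such that the following holds for large $n$. If $y^{(n)}\in W_0$, $R\le\varepsilon_0n$ and $c\in\Gamma_3\cap B_R$, then*
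$$g(cy)\ge\exp\big(-CR\sqrt{R/n}-C\log^2n\big)\,g(y).$$

*Proof.* We may assume $q\ge3$. We turn words for $y$ into words for $cy$ by $O(\log n)$ insertions.

*Good words.* Take $T$ from Lemma 2. Fix finite symmetric sets $U_j\subset\Gamma_j$ such that $\pi_jU_j$ spans $V_j$. For $a\in U_j$ put
$$\hat a=n^ja^{(n)}=\pi_ja+O(1/n).$$
For a word with at most $2Tn$ letters, let $A_k$ be the adjoint map of $X_k^{(n)}$ for the law $*_n$. Thus
$$(X_kxX_k^{-1})^{(n)}=A_kx^{(n)},\qquad A_0=I,\qquad|A_k|\le C,\qquad|A_{k+1}-A_k|\le C/n.$$
Call the word *$\sigma$-good* if, for each $j\ge2$ and each unit vector $\eta\in\mathfrak n_j$, there are $k$ and $a\in U_j$ with $\langle\eta,A_k\hat a\rangle\ge\sigma$.

By (3) and compactness, there is $\sigma>0$ such that
$$\max_{t,\ a\in U_j}\langle\eta,\operatorname{Ad}(\gamma(t))\pi_ja\rangle>3\sigma$$
for all such $j,\eta$ and all geodesics $\gamma$ to $\xi$. This is an open condition on $\gamma$. So there is a neighbourhood $W_0$ such that, for large $n$ and $y^{(n)}\in W_0$,
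$$\mathbb P_y(\#w\le Tn\text{ and $w$ is $2\sigma$-good})\ge\tfrac12.\tag{6}$$
Otherwise a sequence of counterexamples would contradict Lemma 2.

Inserting one letter moves each later point $X_k^{(n)}$ by $O(1/n)$. So for some $\varepsilon_1>0$, the words in (6) stay $\sigma$-good while at most $\varepsilon_1n$ letters are inserted. We check this bound at the end.

*The error.* Start with a word in (6). If the current word has product $y'$, put $E=(cyy'^{-1})^{(n)}$. Initially $|E|\le C(R/n)^3$. An insertion multiplies $y'^{(n)}$ on the left by some $Q$, and replaces $E$ by
$$E*_n(-Q)=E-Q+O(|E||Q|).$$
Write $\eta=E/|E|$, and suppose that
$$\langle\eta,Q\rangle\ge\tau|E|/C,\qquad|Q|\le C\tau|E|.\tag{7}$$
If $\tau$ and $|E|$ are small in terms of $C$, the insertion multiplies $|E|$ by at most $1-\tau/(2C)$. In each stage below, $\tau$ is a sufficiently small constant. All inserted elements are spelled by shortest words in $S$.

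*Stage 1.* As long as $m=\lfloor\tau n^2|E|\rfloor\ge1$, choose $k$ and $a\in U_2$ with $\langle\eta,A_k\hat a\rangle\ge\sigma$. Insert $a^m$ at position $k$. Then $Q=mn^{-2}A_k\hat a$ satisfies (7), and $E$ remains in $\mathfrak n_2$.

This step uses $O(\sqrt m)=O(n|E|^{1/2})$ letters. Since $|E|$ decays geometrically, the stage uses $O(\log n)$ insertions and $O(R\sqrt{R/n})$ letters. It ends with $E\in\mathfrak n_2$ and $|E|=O(n^{-2})$.

*Stage $j$, for $2\le j\le q$.* We start with $E\in\mathfrak n_j$ and $|E|=O(n^{-j})$. Then $\pi_j(cyy'^{-1})$ is bounded. Prepend an element of $\Gamma_j$ of bounded length with this projection. Now $E\in\mathfrak n_{j+1}$, and still $|E|=O(n^{-j})$. If $j=q$, then $E=0$ and we stop.

Otherwise repeat the following step as long as $m=\lfloor\tau n^{j+1}|E|\rfloor\ge1$. For small $\tau$ we have $m\le n$. Choose $k_0$ and $a\in U_j$ with $\langle\eta,A_{k_0}\hat a\rangle\ge\sigma$. Since $\eta\perp V_j$, we have $\langle\eta,A_0\hat a\rangle=O(1/n)$. Divide $[0,k_0]$ into $O(n/m)$ intervals of length at most $m$. One of them, $[k,k']$, satisfies
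$$\langle\eta,(A_{k'}-A_k)\hat a\rangle\ge\frac m{Cn}.$$
Insert $a^{-1}$ at $k$ and $a$ at $k'$. Then $Q\in\mathfrak n_{j+1}$ and
$$Q=n^{-j}(A_{k'}-A_k)\hat a+O(n^{-2j}).$$
Since $2j\ge j+2$, condition (7) holds for large $n$. After $O(\log n)$ steps, each using $O(1)$ letters, we have $|E|=O(n^{-j-1})$.

*Counting.* The final word has product $cy$. We inserted $L=O(R\sqrt{R/n}+\log n)$ letters, which is at most $\varepsilon_1n$ when $\varepsilon_0$ is small. The new word has weight at least $e^{-CL}$ times that of the original. The original is recovered by successively deleting $O(\log n)$ intervals, so the construction is at most $e^{C\log^2n}$-to-one. Sum over the words in (6). ∎

### 4.4 Proof of Proposition A

Choose $W$ compact, inside the interior of $W_0$, and not containing $0$.

If $r\le n^{\beta/2}$, apply Lemma 3 to $h(x)=g(x^{-1}y)$, which is harmonic on a ball of radius $n/C$. This gives the bound $O(1)$.

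Otherwise put $t=\min(r,n/r)^{1/7}$, and choose a perfect square $R\in[rt,4rt]$. Then $R/n\le4\varepsilon^{6/7}$. For small $\varepsilon$ we have $R\le\ell(y)$, so
$$g(y)=\sum_z\mu^{*R}(z)\,g(z^{-1}y).$$
Choose a term that is at least $g(y)/\#B_R$, and take $z'$ from Lemma 5. By (1),
$$g(1)\,g(cy)\ge g(z')\,g\big((z'^{-1}cz)\,z^{-1}y\big).$$
For small $\varepsilon$, Lemma 6 applies to $z^{-1}y$ and $z'^{-1}cz\in\Gamma_3\cap B_{CR}$. We obtain
$$\log g(y)-\log g(cy)\le C\big(r^2/R+R^{3/4}+R\sqrt{R/n}+\log^2n\big)\le Cr/t.$$
The last inequality uses $t^7\le r$, $t^7\le n/r$ and $r>n^{\beta/2}$. The same argument for the pair $(cy,c^{-1})$ gives the reverse bound. ∎

## 5. From the first steps to the initial direction

**Proposition B.** *Let $y_n$ have direction $\xi\in\Omega$, and suppose $K(\cdot,y_n)\to h_\nu$. Let $Y=\nabla\Phi(\theta)$, where $\theta$ has law $\nu$.*

(i) *If $r_n\to\infty$ and $r_n=o(n)$, then $\bar X_{r_n}/r_n$ converges in law to $Y$ under $\mathbb P_{y_n}$.*

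(ii) *Under every limit law of $\gamma_w$, the right derivative $\dot{\bar\gamma}(0)$ exists almost surely and has the law of $Y$.*

*Proof.* Put $\omega=\omega(r)=\min(r,n/r)^{-1/21}$. Let $r_0\le r\le\varepsilon n$, with $r_0$ large and $\varepsilon$ small.

Permuting the first $r$ letters multiplies $X_r^{-1}y_n$ on the left by an element of $\Gamma_2\cap B_{2r}$. Condition on the multiset of these letters. By (4) and Proposition A, their order has density at most $e^{Cr\omega^3}$ with respect to a uniformly random order.

Hoeffding's inequality [Ho] also holds for sampling without replacement. It says that a sum of $k$ samples from a bounded population deviates from its mean by more than $t$ with probability at most $Ce^{-t^2/(Ck)}$. Hence
$$\mathbb P_{y_n}\Big(\max_{k\le r}\big|\bar X_k-\tfrac kr\bar X_r\big|>r\omega\Big)\le Cr\exp\big(Cr\omega^3-r\omega^2/C\big)\le r^{-2}.$$
Here we used that $\omega$ is small and $r\omega^2\ge r^{19/21}$.

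Fix $m\ge r_0$. With probability at least $1-2/m$, none of these events occurs for $m\le r\le\varepsilon n$. In that case $|\bar X_k/k-\bar X_r/r|\le2\omega(r)$ whenever $r/2\le k\le r$. Summing along $k,2k,4k,\dots,r$ gives
$$\Big|\frac{\bar X_k}k-\frac{\bar X_r}r\Big|\le C\big(k^{-1/21}+(r/n)^{1/21}\big)\qquad(m\le k\le r\le\varepsilon n).\tag{8}$$

By (4), the law of the first $m$ letters converges to $\int\mu_\theta^{\otimes m}d\nu(\theta)$. By the law of large numbers, $\bar X_m/m\to Y$ in law as $n\to\infty$ and then $m\to\infty$. Together with (8), this proves (i).

Inequality (8) also shows that a limit curve almost surely satisfies
$$|\bar\gamma(t')/t'-\bar\gamma(t)/t|\le Ct^{1/21}\qquad(0<t'\le t<\varepsilon).$$
So $\dot{\bar\gamma}(0)$ exists. To identify its law, take $k=m$ and $r=\lfloor tn\rfloor$ in (8). Then let $n\to\infty$, $m\to\infty$ and $t\to0$, in that order. ∎

**Proof of Theorem 1(b).** Pass to a subsequence along which both the kernels and the laws of $\gamma_w$ converge. By Lemma 2, the limit curve is almost surely a geodesic to $\xi$. On $\Sigma$ we have $\nabla\Phi\neq0$ and $\vartheta(\nabla\Phi(\theta))=\theta$. By Proposition B(ii), the limit curve therefore has an initial covector, and its law is $\nu$. ∎

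## 6. Generic directions

**Normal geodesics.** A control $u\in L^2([0,1],V)$ determines a horizontal curve $\gamma$ from $0$ with $\dot{\bar\gamma}=u$. The endpoint map $u\mapsto\gamma(1)$ is smooth. Its differential, right-translated to $0$, is $v\mapsto\int\operatorname{Ad}(\gamma(t))v(t)\,dt$, with image $\mathcal R_1(\gamma)$. Call $\dim\mathcal R_1(\gamma)$ the *rank* of $\gamma$.

Constant-speed geodesics minimize $\int L(u)$ for their endpoint, where $L=\frac12\|\cdot\|^2$. Call such a geodesic *normal*, with multiplier $\lambda\in\mathfrak n$, if
$$\langle\nabla L(u(t)),v\rangle=\langle\lambda,\operatorname{Ad}(\gamma(t))v\rangle\qquad(v\in V).\tag{9}$$
Geodesics of full rank are normal, by Lagrange's rule.

The map $(\nabla L)^{-1}$ is Lipschitz, and smooth away from $0$. So (9) is an ordinary differential equation that determines $\gamma$ from $\lambda$. Its endpoint $\operatorname{Exp}(\lambda)$ is smooth near any $\lambda$ whose solution exists on $[0,1]$ with nowhere vanishing control. The differential of $\operatorname{Exp}$ factors through that of the endpoint map.

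**Proof of Theorem 1(a).** If $q\le2$, then $\mathfrak n_2=V_2$, so $\Omega=G\setminus\{0\}$. In general $\Omega$ is open, by compactness of geodesics.

*Density.* Let $k(\xi)$ be the least rank of a geodesic to $\xi$. This function is lower semicontinuous. So every nonempty open subset of $G\setminus\{0\}$ contains a nonempty open set $O$ on which it takes a constant value $k$. By (3), it suffices to show that $k=\dim\mathfrak n$.

Call $\xi\in O$ *fair* if $\frac12d^2-\phi$ has a local minimum at $\xi$ for some smooth $\phi$. Fair points are dense, since $d$ is continuous. A constant-speed geodesic to a fair point locally minimizes $\int L(u)-\phi(\gamma(1))$. So it is normal, with multiplier given by $d\phi(\xi)$. It is therefore unique, and has rank $k$.

Fix a fair point $\xi_0$, with geodesic $\gamma_0$. Choose a basis $\operatorname{Ad}(\gamma_0(t_i))v_i$, $1\le i\le k$, of $\mathcal R_1(\gamma_0)$, with $v_i\in V$. The geodesic $\gamma$ to a nearby fair point is uniformly close to $\gamma_0$. So the vectors $\operatorname{Ad}(\gamma(t_i))v_i$ form a uniformly independent basis of $\mathcal R_1(\gamma)$. By (9), the multiplier is bounded on this basis. Its orthogonal projection to $\mathcal R_1(\gamma)$ is thus a uniformly bounded multiplier.

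Taking limits of fair points, every point near $\xi_0$ is the endpoint of a normal geodesic of rank at most $k$. If $k<\dim\mathfrak n$, all these points are critical values of $\operatorname{Exp}$. This contradicts Sard's theorem.

*Uniqueness almost everywhere.* Pansu's theorem [P] states that a real Lipschitz function on a Carnot group is almost everywhere differentiable, with a group homomorphism as derivative. Apply it to $\eta\mapsto d(\eta^{-1})$. For almost every $\xi$ there is $\theta(\xi)\in V$ with
$$d(x^{-1}*\xi)=d(\xi)-\langle\theta(\xi),\bar x\rangle+o(d(x))\qquad(x\to0).\tag{10}$$
The triangle inequality gives $\langle\theta(\xi),v\rangle\le\|v\|$ for all $v\in V$, so $\theta(\xi)\in D$.

For $x=\gamma(t)$ on a geodesic to $\xi$, (10) gives $\langle\theta(\xi),\bar x\rangle\sim d(x)\ge\|\bar x\|$. Hence $\theta(\xi)\in\Sigma$, and the direction of $\bar x$ tends to the outer normal there. So $\Theta(\xi)=\{\theta(\xi)\}$. ∎

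**Proof of Theorem 1(c).** Put $d_n(\xi)=-\frac1n\log g(y_n(\xi))$. By Lemma 2, $d_n\to d$ locally uniformly on $G\setminus\{0\}$. For $s\in S$,
$$\log K(s,y_n(\xi))=n\big[d_n(\xi)-d_n((s^{-1})^{(n)}*_n\xi)\big].$$
Left translations preserve Lebesgue measure. So for $\phi\in C_c^\infty(G\setminus\{0\})$,
$$\int\phi\log K(s,y_n)=\int d_n(\xi)\,n\big[\phi(\xi)-\phi(s^{(n)}*_n\xi)\big]\,d\xi\ \longrightarrow\ -\int d(\xi)\,\partial_t\phi(t\bar s*\xi)\big|_{t=0}\,d\xi.$$
By (10) and dominated convergence, the limit equals $\int\phi\,\langle\theta(\xi),\bar s\rangle$. Hence the uniformly bounded functions
$$f_{n,s}(\xi)=\log K(s,y_n(\xi))-\langle\theta(\xi),\bar s\rangle$$
tend to $0$ weak-$*$.

When $y_n(\xi)\ne1$, harmonicity gives $\sum_s\mu_{\theta(\xi)}(s)e^{f_{n,s}}=1$. Equivalently,
$$\sum_s\mu_{\theta(\xi)}(s)\big(e^{f_{n,s}}-1-f_{n,s}\big)=-\sum_s\mu_{\theta(\xi)}(s)f_{n,s}.$$
The terms on the left are nonnegative. Integrating over compact sets shows that $f_{n,s}\to0$ locally in measure. Every subsequence therefore has a further subsequence along which $f_{n,s}\to0$ almost everywhere.

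At such a point $\xi$, any limit $h_\nu$ of the kernels satisfies $h_\nu(s)=e^{\langle\theta(\xi),\bar s\rangle}$ for all $s\in S$. By Jensen's inequality, the barycentre $\theta'$ of $\nu$ satisfies $\langle\theta'-\theta(\xi),\bar s\rangle\le0$ for all $s\in S$. The vectors $\bar s$ positively span $V$, so $\theta'=\theta(\xi)$. This is an extreme point of $D$, so $\nu$ is the point mass there. ∎

## 7. The Heisenberg group: proof of Theorem 2

### 7.1 Geodesics

We recall the classical isoperimetric description, with a proof that allows asymmetric norms.

Here $\operatorname{Ad}(v,z)v'=(v',\langle Jv,v'\rangle)$. So every nonconstant geodesic has full rank and is normal. Since $\nabla L(u)=\|u\|\vartheta(u)$, equation (9) becomes
$$\theta(t):=\vartheta(\dot{\bar\gamma}(t))=\theta(0)+\beta J\bar\gamma(t)\tag{11}$$
for some real $\beta$. If $\beta=0$, then $\bar\gamma$ is a segment. Otherwise $\theta(t)$ moves monotonically along $\Sigma$, counterclockwise exactly when $\beta>0$.

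It makes at most one full turn. Otherwise, replace the first turn by one starting at another point of $\Sigma$. This preserves length and endpoint, and produces a geodesic with a corner, contradicting (11).

Geodesics to $(0,z)$, $z\ne0$, therefore make exactly one turn. A geodesic to $(v,z)$ with $v\ne0$ and $\beta\ne0$ traces the arc of a cap $D\cap\{\langle\cdot,v\rangle\ge t\}$. The chord has length $\chi=|\beta||v|$, the cap has area $A=\beta^2|z|$, and $z$ has the sign of $\beta$.

As functions of the depth $p$ of the cap, $A'=\chi$ and $\chi$ is strictly concave. Thus
$$\chi(p)^2=\int_0^p2\chi\chi'>2\chi'(p)A(p).$$
So $A/\chi^2$ is strictly increasing, and it runs from $0$ to $\infty$.

Hence for $v\ne0$ the geodesic is unique, and its initial covector is the point $\theta(v,z)$ of §1.3. This function is continuous and dilation invariant. As $|z|/|v|^2\to\infty$, the cap exhausts $D$, and so
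$$\theta(v,z)-\vartheta(-v)\to0.\tag{12}$$

To prove Theorem 2 we may pass to subsequences. So assume that $y_n$ has a direction $\xi$ and that $K(\cdot,y_n)\to h_\nu$. If $\bar\xi\ne0$, Theorem 1(b) gives the result. It remains to treat $\bar\xi=0$.

### 7.2 Constant projection

First let $y_n$ be central. Pass to a limit $(\gamma,\tau)$ in law of $(\gamma_w,\#w/n)$. Note that $\tau$ is bounded away from $0$.

Fix $a\in[0,1)$. Since $y_n$ is central, cyclically rotating $w$ by $\lfloor a\#w\rfloor$ letters preserves $\mathbb P_{y_n}$. By Proposition B(ii), the right derivative $\dot{\bar\gamma}(a\tau)$ therefore exists almost surely and has the law of $Y$.

By Fubini's theorem, almost surely $\dot{\bar\gamma}(t)\in\nabla\Phi(\Sigma)$ for almost every $t\in[0,\tau]$. The curve $\gamma$ is a monotone reparametrization of one full turn (11). So $\dot{\bar\gamma}=\nabla\Phi(\theta(t))$ almost everywhere, and
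$$\nu=\mathbb E\Big[\frac1\tau\int_0^\tau\delta_{\theta(t)}\,dt\Big],\qquad|\dot\theta|=|\beta|\,|\nabla\Phi(\theta)|,$$
where $\delta_\theta$ denotes a point mass. Since $\theta(t)$ goes once around $\Sigma$, its normalized occupation measure is $\nu_0$. Hence $\nu=\nu_0$.

For a general constant projection $v$, write $y_n=x_0c_n$ with $\bar x_0=v$ and $c_n$ central. The identity
$$K(x,x_0c_n)=\frac{K(x_0^{-1}x,c_n)}{K(x_0^{-1},c_n)}\tag{13}$$
gives $\nu=\nu_v$. This proves (b).

### 7.3 The intermediate range

Now suppose that $r=\lceil|v_n|\rceil\to\infty$, $r=o(n)$ and $v_n/r\to v_\infty$. Write $y_n=x_nc_n$ with $\ell(x_n)=O(r)$ and $c_n$ central. Then $c_n$ also has direction $\xi$. We claim that for each fixed $A$,
$$\log K(x,c_n)=\|\bar x\|+o(r)\quad\text{uniformly for }x\in B_{Ar}.\tag{14}$$

By (1) and Proposition A, elements $x,x'$ of length $O(r)$ satisfy
$$|\log K(x,c_n)-\log K(x',c_n)|\le C|\bar x-\bar x'|+o(r).\tag{15}$$

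For the upper bound in (14), take $x'$ from Lemma 1 with $\bar x'=\bar x$. By (1), $K(x',c_n)\le g(1)/g(x')\le e^{\|\bar x\|+o(r)}$. Now use (15).

For the lower bound, we may assume that $\bar x/r$ converges. If the limit is $0$, use (15) with $x'=1$. Otherwise the limit is $t\nabla\Phi(\theta)$ for some $t>0$ and $\theta\in\Sigma$. Put $k=\lfloor tr\rfloor$, and fix $\varepsilon>0$.

The measure $\nu_0$ has full support. So by §7.2 and Proposition B(i), $\mathbb P_{c_n}(|\bar X_k-\bar x|\le\varepsilon r)$ stays bounded away from $0$. By (4), some $x'\in B_k$ with $|\bar x'-\bar x|\le\varepsilon r$ satisfies $\mu^{*k}(x')K(x',c_n)\ge r^{-C}$. By (2) and (15),
$$\log K(x,c_n)\ge\|\bar x\|-C\varepsilon r-o(r).$$
This proves (14).

Combine (2), (4), (13) and (14). Uniformly in $p$,
$$\mathbb P_{y_n}(\bar X_r=p)\le\exp\big(-\|p\|+\|p-v_n\|-\|{-v_n}\|+o(r)\big).$$
There are only polynomially many possible values of $p$. So by Proposition B(i), almost surely
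$$\|Y-v_\infty\|=\|Y\|+\|{-v_\infty}\|.$$
Since $\Sigma$ is smooth, this forces $Y$ to be a positive multiple of $-v_\infty$. Thus $\nu$ is the point mass at $\vartheta(-v_\infty)$. Together with (12), this proves (a).

### 7.4 The topology

By (a) and (b), the Martin boundary consists of the $h_{\nu_v}$ for $v\in\mathbb Z^2$ and the characters given by $\Sigma$. The measures $\nu_v$ are distinct and have full support. If $|v|\to\infty$ and $v/|v|\to v_\infty$, they concentrate at the unique maximum point $\vartheta(-v_\infty)$ of $-\langle\cdot,v_\infty\rangle$.

We thus have a continuous bijection from the compact space $\mathbb Z^2\sqcup S^1$ onto the boundary. It is therefore a homeomorphism. ∎

## 8. Proof of Theorem 3

(a) The abelian case is the Ney–Spitzer theorem. If $q\ge2$, take $1\ne c\in\Gamma_q$. It is central, and $\bar c=0$.

Conditionally on its length, a word with law $\mathbb P_{c^i}$ is invariant in law under cyclic rotation. The projections of its letters sum to $0$. So the projection of the first letter has mean zero:
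$$\sum_s\mu(s)K(s,c^i)\,\bar s=0.$$
Every limit point $h_\nu$ of $K(\cdot,c^i)$ therefore satisfies $\int\nabla\Phi\,d\nu=0$. Since $\nabla\Phi$ does not vanish on $\Sigma$, the measure $\nu$ is not a point mass. So $h_\nu$ is not minimal.

(b) For $\mu=\lambda p$ we have $D=\{\cosh\theta_1+\cosh\theta_2\le2/\lambda\}$. Define $\rho>0$ by $\cosh\rho=2/\lambda-1$. Then
$$\rho^{-1}D=\Big\{(t_1,t_2):\ \sum_{i=1}^2\frac{\sinh^2(\rho t_i/2)}{\sinh^2(\rho/2)}\le1\Big\}.$$
For $0<t<1$, the ratio $\sinh(\rho t/2)/\sinh(\rho/2)$ strictly decreases in $\rho$, because $x\coth x$ is strictly increasing. So
$$\alpha(\lambda)=\frac{\operatorname{area}(D)}{8\rho^2}$$
is strictly monotone in $\lambda$.

The number $\alpha(\lambda)$ is the ratio of area to squared chord length for the upper half of $D$. Hence, for $\alpha>0$, we have $\theta(e_2,\alpha)=(\rho,0)=\theta(e_1,0)$ exactly when $\alpha=\alpha(\lambda)$. Interlace the two sequences
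$$(ie_1,0)\qquad\text{and}\qquad\big(ie_2,\lfloor\alpha(\lambda)i^2\rfloor\big).$$
By Theorem 2(a), the resulting sequence converges in the Martin compactification of $\lambda p$. It converges in that of no other $\lambda'p$ with $0<\lambda'<1$. ∎
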